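\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\floor}[1]{\lfloor #1\rfloor}

\title[Newforms with coefficients in a fixed field]{Upper bounds in the weight aspect for newforms with coefficients in a fixed number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

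\begin{abstract}
Fix a level and a nebentype character that is primitive and sufficiently ramified at some prime $p$. We prove that, for any number field $K$, only $O(X^{1+\varepsilon})$ of the roughly $X^2$ newforms of weight at most $X$ have coefficients in $K$. So the discriminants of the Hecke fields tend to infinity along a set of newforms of density one. The result covers level $\Gamma_1(4)$, where the exponent $1$ is optimal.
\end{abstract}

\maketitle

This article concerns the growth of Hecke fields when the level is fixed and the weight varies. We first describe the problem and our result. The text contains the precise hypotheses and some variants.

Let $p$ be a prime, let $N$ be prime to $p$, and let $\chi$ be a Dirichlet character modulo $Np^m$. Write $\cF_\chi(X)$ for the set of cuspidal newforms $f=\sum a_n(f)q^n$ with nebentype $\chi$, level dividing $Np^m$, and weight $2\le k\le X$. Its size has order of magnitude $X^2$. The Hecke field $\Q(f)$ is the number field generated by the $a_n(f)$. Maeda's conjecture (\cite{HidaMaeda}) and its analogs in higher level (see \cite{Tsaknias,Roberts}) lead one to expect that $\Q(f)$ is large when $k$ is large, apart from the forms with complex multiplication. A basic quantitative form of this expectation is that
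\begin{equation}\label{eqn:problem}
\#\{f\in\cF_\chi(X) : \Q(f)\subset K\}=o(X^2)\quad\text{for every number field $K$.}
\end{equation}
Equivalently, the discriminant of $\Q(f)$ should tend to infinity along a set of density one. To our knowledge, \eqref{eqn:problem} has not been established for any level and character.

We prove it, with a saving of almost a full power of $X$, once $\chi$ is ramified enough at $p$. More precisely, there is an integer $m_0=m_0(N,p)$ such that if $m\ge m_0$ and $p^m$ divides the conductor of $\chi$, then
\begin{equation}\label{eqn:main-intro}
\#\{f\in\cF_\chi(X) : a_p(f)\in K\}\ll X^{1+\varepsilon}
\end{equation}
for every number field $K$ and every $\varepsilon>0$ (see Theorem \ref{thm:main}). When $N=1$ and $p$ is $2$ or $3$, one can take $m_0=2$. In level $\Gamma_1(4)$ the forms with complex multiplication show that the exponent $1$ cannot be lowered. By twisting, we get the same bound for the newforms of any fixed level and character, the trivial character included, that have coefficients in $K$ and are sufficiently ramified principal series at $p$ (Corollary \ref{cor:twist}).

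Here is an outline of the proof. The hypothesis on $\chi$ has two effects. First, $a_p(f)$ is a Weil number. If it lies in $K$, then its $p$-adic logarithm has the form
\begin{equation}\label{eqn:arith-intro}
\log a_p(f)=h_1c_1+\dots+h_rc_r,
\end{equation}
where the $c_j$ depend only on $K$ and the $h_j$ are integers of size $O(k)$. Second, $f$ lies in the ``spectral halo'' of the eigencurve. The halo is a union of families of bounded degree over an annulus, on each of which $|a_p|=|w|^\alpha$. Here $w$ is the coordinate on weight space and $\alpha$ is a rational number. Since $a_p/w^\alpha$ has constant absolute value, we can show that
\begin{equation}\label{eqn:analytic-intro}
\log a_p=\alpha\log w+\text{``bounded''}
\end{equation}
with a bound that is independent of $\alpha$. A determinant argument, applied to the integer points $(k,h_1,\dots,h_r)$, places the pairs $(k,\log a_p(f))$ from any one family on $O(X^\varepsilon)$ algebraic curves of bounded degree. But $\log w$ is unbounded on a residue disc, and so \eqref{eqn:analytic-intro} prevents a family with $\alpha\neq0$ from meeting such a curve in more than $O(|\alpha|^{-1})$ of our weights. Summing over $\alpha\ll X$ gives \eqref{eqn:main-intro}.

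The number of families involved grows with $X$, so everything must be uniform in $\alpha$. This is why we do not quote the $p$-adic Pila--Wilkie theorem of Cluckers, Comte, and Loeser (\cite{CCL}). It applies to a single definable family of sets, and we do not know that the components of the halo form one. We prove the counting result we need directly, by a version of the determinant method of Bombieri--Pila and Heath-Brown (\cite{BombieriPila,HeathBrown}; see also \cite{PilaWilkie}). As in the work of Binyamini and Novikov (\cite{BinyaminiNovikov}), division by a monic polynomial takes the place of a parametrization.

Much more is known when the weight is fixed and the level grows. Serre (\cite{Serre}) showed that Hecke fields of bounded degree then have density zero, provided the levels avoid a fixed prime. This was extended by Shin--Templier (\cite{ShinTemplier}) and Binder (\cite{Binder}). Hida (\cite{Hida}) proved a growth theorem along ordinary families, in fixed weight with growing nebentype, and the idea of playing the Weil number $a_p$ against its $p$-adic analytic variation is his. All of these arguments use finiteness properties of Weil numbers of one given weight, which are lost when $k$ grows. In the weight aspect, Calegari and Sardari (\cite{CalegariSardari}) proved a finiteness theorem for the single value $a_p=0$, at a prime not dividing the level.

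We stress two limitations. Our result is an average over weights, and it bounds discriminants from below, not degrees. Section \ref{sec:maeda} discusses what remains open.

\subsection*{Organization}
Sections \ref{sec:log} and \ref{sec:integer-points} contain the analytic and Diophantine estimates, and no modular forms appear in them. Section \ref{sec:halo} recalls the halo. In Sections \ref{sec:log-eigenvalues} and \ref{sec:weil} we prove \eqref{eqn:analytic-intro} and \eqref{eqn:arith-intro}. The main theorem is deduced in Section \ref{sec:count}. Section \ref{sec:example} treats level $\Gamma_1(4)$ as an example, and Section \ref{sec:maeda} compares the theorem with what is expected.

\subsection*{Notations}
We view number fields inside $\overline\Q\subset\C$ and fix an embedding $\overline\Q\subset\C_p$. The symbols $|\cdot|$ and $v$ denote the absolute value and valuation on $\C_p$, with $|p|=1/p$ and $v(p)=1$. The ordinary absolute value is $|\cdot|_\infty$. We write $\cO$ for the ring of integers of $\C_p$. A polynomial over a valuation ring is \emph{primitive} if one of its coefficients is a unit. Degrees of polynomials are total degrees.

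We write $\log:\C_p^\times\to\C_p$ for the $p$-adic logarithm with $\log p=0$, and $\ln$ for the real logarithm. For a power series $F=\sum F_iz^i$ we put $|F|_\rho=\sup_i|F_i|\rho^i$.

\section{A consequence of the growth of the logarithm}\label{sec:log}

In this section we fix an integer $d\ge1$, a real number $C_0\ge1$, a radius $\sigma\in|\C_p^\times|$ with $\sigma<1$, and a non-constant power series $\xi(z)$ that converges on the closed unit disc. Implied constants may depend on these four data. Put $L(z)=\log(1+z)$.

\begin{definition}\label{defn:log-curve}
Let $\alpha\in\C_p$ with $|\alpha|\le C_0$. A \emph{logarithmic curve of residue $\alpha$} is a set
\begin{equation*}
\cC=\{(z,\alpha L(z)+\beta)\in\C_p^2 : |z|<1 \text{ and } H(z,\beta)=0\}.
\end{equation*}
Here $H(z,Y)$ is a monic polynomial in $Y$, of degree between $1$ and $d$, whose coefficients are analytic on $|z|<1$, and whose roots satisfy $|\beta|\le C_0$ for every such $z$.
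\end{definition}

Our first result bounds the intersection of a logarithmic curve with an algebraic one. The bound does not depend on $H$.

\begin{proposition}\label{prop:zeros}
Let $\cC$ be a logarithmic curve of residue $\alpha\ne0$, and let $G\in\C_p[x,y]$ be non-zero of degree at most $B$. Then
\begin{equation*}
\#\{z : |z|\le\sigma \text{ and } G(\xi(z),y)=0\text{ for some }(z,y)\in\cC\}\ll_B|\alpha|^{-1}.
\end{equation*}
\end{proposition}

\begin{proof}
Let $d'$ be the degree of $H$ and put
\begin{equation*}
\Phi(z)=\prod_{\beta}G\bigl(\xi(z),\alpha L(z)+\beta\bigr),
\end{equation*}
where $\beta$ runs over the $d'$ roots of $H(z,Y)$. By symmetry, $\Phi$ is analytic on $|z|<1$. We must bound its number of zeros in $|z|\le\sigma$.

Since $\xi$ is not constant, $g\mapsto|g(\xi)|_\sigma$ and $g\mapsto|g(\xi)|_1$ are norms on the finite-dimensional space of polynomials $g(x)$ of degree at most $B$. They are therefore equivalent. Write $G=\sum_i g_i(x)y^i$ and $n_i=|g_i(\xi)|_1$. There is then a constant $C_1>1$, depending only on $\xi$, $\sigma$ and $B$, such that
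\begin{equation}\label{eqn:norm-equiv}
n_i/C_1\le|g_i(\xi)|_\rho\le n_i\qquad(\sigma\le\rho\le1).
\end{equation}

For $j\ge0$ let $\rho_j=p^{-1/(p^j(p-1))}$. The Taylor series of $L$ gives
\begin{equation*}
\ell_j:=|\alpha L|_{\rho_j}=|\alpha|\,p^{\,j-1/(p-1)}.
\end{equation*}
Call $j$ good if the following conditions hold:
\begin{enumerate}
\item[(a)] $\rho_j\ge\sigma$ and $\ell_j>C_0$;
\item[(b)] if $i\ne i'$ and $n_in_{i'}\ne0$, then $n_i\ell_j^{\,i}/(n_{i'}\ell_j^{\,i'})$ lies outside $[C_1^{-1},C_1]$.
\end{enumerate}
Since $|\alpha|\le C_0$, condition (a) holds as soon as $p^j$ exceeds a constant multiple of $|\alpha|^{-1}$. The ratio in (b) is multiplied by $p^{i-i'}$ when $j$ increases by one, so (b) fails for only $O_B(1)$ values of $j$. Hence there is a good $j$ with $p^j\ll_B|\alpha|^{-1}$. Fix one, and let $\mu=\max_i n_i\ell_j^{\,i}>0$.

Choose $z$ with $|z|=\rho_j$ at which $L$ and all the $g_i(\xi)$ attain their norms $|\cdot|_{\rho_j}$. This is possible because the residue field is infinite. By (a), every $y$ with $(z,y)\in\cC$ has $|y|=\ell_j$. By (b) and \eqref{eqn:norm-equiv}, one term of $\sum g_i(\xi(z))y^i$ is strictly larger than all the others, and it has absolute value at least $\mu/C_1$. On the other hand, all points of $\cC$ with $|z|\le\rho_{j+1}$ have $|y|\le p\ell_j$. Therefore
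\begin{equation}\label{eqn:two-radii}
|\Phi|_{\rho_j}\ge(\mu/C_1)^{d'}\qquad\text{and}\qquad|\Phi|_{\rho_{j+1}}\le(p^B\mu)^{d'}.
\end{equation}
In particular $\Phi\neq0$. If $\Phi$ has $t$ zeros in $|z|\le\rho_j$, then its Newton polygon shows that $|\Phi|_{\rho_{j+1}}\ge(\rho_{j+1}/\rho_j)^t|\Phi|_{\rho_j}$. As $\rho_{j+1}/\rho_j=p^{1/p^{j+1}}$, we deduce from \eqref{eqn:two-radii} that
\begin{equation*}
t\le p^{j+1}d\left(B+\frac{\ln C_1}{\ln p}\right)\ll_B|\alpha|^{-1}.\qedhere
\end{equation*}
\end{proof}

In the other direction, there are polynomials that are very small on short pieces of a logarithmic curve.

\begin{lemma}\label{lemma:auxiliary}
There is a constant $A\ge1$ with the following property. For every logarithmic curve $\cC$, every $z_1$ with $|z_1|\le\sigma$, and every integer $D\ge1$, there is a primitive $Q\in\cO[x,y]$ of degree at most $D$ such that
\begin{equation*}
|Q(\xi(z),y)|\le A^D\left(\frac{|z-z_1|}{\sigma}\right)^{\floor{D^2/2d}}
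\end{equation*}
for all $(z,y)\in\cC$ with $|z|\le\sigma$.
\end{lemma}

\begin{proof}
Choose a power $\lambda$ of $p$ such that $A:=|\lambda|^{-1}$ is at least as large as each of $|\xi|_\sigma$, $C_0|L|_\sigma$ and $C_0$. Let $t=(z-z_1)/\varpi$, where $|\varpi|=\sigma$. Then $\lambda\xi$ lies in the ring $\cO\langle t\rangle$ of analytic functions bounded by $1$ on $|z|\le\sigma$. So do the coefficients of the monic polynomial
\begin{equation*}
H_1(Y)=\prod_\beta\bigl(Y-\lambda(\alpha L+\beta)\bigr).
\end{equation*}
Put $J=\floor{D^2/2d}$. The $\cO$-module $\cO\langle t\rangle[Y]/(H_1,t^J)$ is free of rank at most $dJ\le D^2/2$. There are more than $D^2/2$ monomials of degree at most $D$ in two variables. So there is a primitive $Q_1$ of degree at most $D$ with $Q_1(\lambda\xi,Y)\in(H_1,t^J)$. At the points in the statement we get $|Q_1(\lambda\xi(z),\lambda y)|\le|t|^J$. Finally, $Q_1(\lambda x,\lambda y)$ becomes primitive after multiplication by a scalar of absolute value at most $A^D$. Let $Q$ be the result.
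\end{proof}

\section{Integer points and plane curves}\label{sec:integer-points}

For $c\in\C_p^r$ and $h\in\Z^r$ we write $c\cdot h=\sum_jc_jh_j$.

\begin{definition}\label{defn:diophantine}
The vector $c$ is \emph{Diophantine} if there is a $C>0$ such that $|c\cdot h|\ge X^{-C}$ whenever $X\ge2$ and $h\in\Z^r$ is non-zero with all $|h_j|_\infty\le X$.
\end{definition}

The next result converts the approximate equations supplied by Lemma \ref{lemma:auxiliary} into an exact one.

\begin{proposition}\label{prop:determinant}
Fix a Diophantine $c\in\C_p^r$, real numbers $\varepsilon>0$ and $A\ge1$, and an integer $d\ge1$. There is an integer $B$ with the following property.

Let $X\ge2$, and let $S\subset\Z\times\Z^r$ be a set of points whose coordinates all lie in $[-X,X]$. Assume that for every $D\ge1$ there is a primitive $Q\in\cO[x,y]$ of degree at most $D$ such that
\begin{equation}\label{eqn:flat}
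|Q(k,c\cdot h)|\le A^DX^{-\varepsilon\floor{D^2/2d}}\qquad\text{for all }(k,h)\in S.
\end{equation}
Then there is a non-zero $G\in\C_p[x,y]$ of degree at most $B$ such that $G(k,c\cdot h)=0$ for all $(k,h)\in S$.
\end{proposition}

\begin{proof}
If $r=0$ take $G=y$. Assume $r\geq1$ and that the proposition is false. Then for each $n$ there is a pair $(X_n,S_n)$ that satisfies the hypothesis but admits no $G$ of degree at most $n$. The set $S_n$ has more than $n$ elements, so $X_n\to\infty$. We pass to a limit along a non-principal ultrafilter on the indices $n$. ``Almost all $n$'' refers to that ultrafilter.

\medskip\noindent\emph{Step 1: the limit.}
For an element $x=(x_n)$ of the ultrapower of $\C_p$, put
\begin{equation*}
\nu(x)=\lim_n\frac{-\ln|x_n|}{\ln X_n}\in[-\infty,+\infty].
\end{equation*}
The elements with $\nu>-\infty$ form a valuation ring, and its maximal ideal consists of those with $\nu=+\infty$. Let $\Omega$ be the residue field. Then $\nu$ induces a real valuation on $\Omega$, and it vanishes on the non-zero constant sequences. We call $x\in\Omega$ integral if $\nu(x)\ge0$.

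Let $\Lambda$ be the subring of the ultrapower of $\Z$ formed by the $(x_n)$ such that $|x_n|_\infty\ll X_n^{\tau}$ for some real $\tau$. A non-zero integer $x_n$ satisfies $1\ge|x_n|\ge|x_n|_\infty^{-1}$. So for non-zero $x\in\Lambda$,
\begin{equation}\label{eqn:liouville}
|x_n|_\infty\ll X_n^{\tau}\implies 0\le\nu(x)\le\tau.
\end{equation}
Thus $\Lambda$ embeds in $\Omega$. Let $\Omega_0\subset\Omega$ be its fraction field, which has characteristic zero. Since $c$ is Diophantine, $\nu(c\cdot h)<\infty$ for all non-zero $h\in\Lambda^r$. In other words, $c_1,\dots,c_r\in\Omega$ are linearly independent over $\Omega_0$.

Let $S\subset\Lambda^{r+1}$ be the ultraproduct of the $S_n$. Write $x_0,\dots,x_r$ for the coordinate functions on affine $(r+1)$-space. Let $Z$ be an irreducible component of the Zariski closure of $S$ over $\Omega_0$, with its reduced structure. Note that $S\cap Z$ is dense in $Z$. We make the following claim:
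\begin{equation}\label{eqn:claim}
\text{for each $j\ge1$, the functions $x_0$ and $x_j$ are algebraically dependent on $Z$.}
\end{equation}

\medskip\noindent\emph{Step 2: the claim suffices.}
Assume \eqref{eqn:claim} for all $Z$. Multiplying over the finitely many components and clearing denominators, we find non-zero polynomials $q_j\in\Lambda[x_0,x_j]$ that vanish on $S$. Let $b$ bound their degrees. By \L o\'s's theorem, for almost all $n$ there are non-zero $q_{j,n}\in\Z[x_0,x_j]$ of degree at most $b$ that vanish on $S_n$.

Fix such an $n$. Over an algebraic closure of $\C_p(x_0)$, factor $q_{j,n}=l_j(x_0)\prod_i(x_j-\gamma_{j,i})$, and put
\begin{equation*}
G(x_0,y)=\prod_{j}l_j(x_0)^{b^r+1}\prod_{i_1,\dots,i_r}\bigl(y-c_1\gamma_{1,i_1}-\dots-c_r\gamma_{r,i_r}\bigr).
\end{equation*}
The second product is symmetric in the roots of each $q_{j,n}$ and has degree at most $b^r$ in each root. So $G$ is a non-zero polynomial, it is divisible by every $l_j$, and its degree is bounded in terms of $b$ and $r$. It vanishes at $(k,c\cdot h)$ for all $(k,h)\in S_n$. For large $n$ this contradicts the choice of $S_n$.

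\medskip\noindent\emph{Step 3: local coordinates.}
It remains to prove \eqref{eqn:claim}. Suppose it fails, and let $g=\dim Z\geq2$. One of the forms $dx_0\wedge dx_j$ is then non-zero at some smooth point $P\in S\cap Z$ of $Z$. Put $y=\sum_jc_jx_j$. At $P$ the forms $dx_0\wedge dx_j$ are $\Omega_0$-rational vectors, and the $c_j$ are linearly independent over $\Omega_0$. Hence $dx_0\wedge dy$ is non-zero at $P$. So we can choose local coordinates $u=(u_1,\dots,u_g)$ on $Z_\Omega$ at $P$, with $u_1=x_0$, $u_2=y$, and the other $u_i$ among the $x_j$. The values $x_j(P)$ and $u_i(P)$ are integral.

Expand each $x_j$ as a power series in $u-u(P)$. We assert that there is a $C_2\ge0$ such that
\begin{equation}\label{eqn:taylor}
\text{all coefficients of degree $i$ have $\nu\ge-C_2i$.}
\end{equation}
Indeed, $u$ together with $r+1-g$ local equations for $Z$ gives a polynomial self-map of affine space whose Jacobian at $P$ is invertible. For $i\geq1$, the coefficients of degree $i$ in its formal inverse are polynomials over $\Z$, of degree at most $2i-1$, in a fixed finite set of elements of $\Omega$. This proves \eqref{eqn:taylor} for the $x_j$. The property is preserved by products, so it holds for every monomial in the $x_j$.

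\medskip\noindent\emph{Step 4: two estimates for a minor.}
Fix $D\ge1$ and put $J=\floor{D^2/2d}$. Let $V$ be the $\Omega$-vector space of functions on $Z_\Omega$ given by polynomials of degree at most $2D$. Let $a=\dim V$ and $a'=\binom{D+g}{g}$. Since $a\ll D^g$, the ratio $a/a'$ is bounded independently of $D$.

Choose a basis of $V$ consisting of monomials in the $x_j$ of degree at most $2D$. Since $S\cap Z$ is dense, we can choose $a$ points of $S\cap Z$ at which the matrix $E$ of values of this basis is invertible. The matrix $E$ is integral, and \eqref{eqn:liouville} gives $\nu(\det E)\le2Da$. By Jacobi's formula for the minors of an inverse, every minor of $E^{-1}$ has $\nu\ge-2Da$.

The polynomials in \eqref{eqn:flat} define in the limit an integral, primitive polynomial $Q$ over $\Omega$ of degree at most $D$. It satisfies $\nu(Q(u_1,u_2))\ge\varepsilon J$ at all points of $S$. Consider the $a'$ elements $Q(u_1,u_2)u^I$ of $V$, where $u^I$ runs over the monomials of degree at most $D$ in $u$. Let $F$ be the $a\times a'$ matrix of their coordinates in our basis. All entries of $EF$ have $\nu\ge\varepsilon J$. The Cauchy--Binet formula, applied to $F=E^{-1}(EF)$, shows that
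\begin{equation}\label{eqn:minor-lower}
\text{every $a'\times a'$ minor of $F$ has $\nu\ge a'\varepsilon J-2Da$.}
\end{equation}

Next, let $T$ be the matrix of the map that sends an element of $V$ to its Taylor polynomial of degree $2D$ at $P$, written in the monomials in $u-u(P)$. By \eqref{eqn:taylor}, the entries of $T$ have $\nu\ge-2DC_2$. A polynomial of degree at most $2D$ in $u$ is its own Taylor polynomial. So $TF$ is the matrix of multiplication by $Q(u_1,u_2)$, from polynomials in $u$ of degree at most $D$ to those of degree at most $2D$. Since $u(P)$ is integral, the bases used on both sides are bases for the integral polynomials. Since $Q$ is primitive, multiplication by $Q$ remains injective over the residue field of $\nu$. Therefore some $a'\times a'$ minor of $TF$ has $\nu=0$. By Cauchy--Binet again,
\begin{equation}\label{eqn:minor-upper}
\text{some $a'\times a'$ minor of $F$ has $\nu\le2DC_2a'$.}
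\end{equation}
Comparing \eqref{eqn:minor-lower} with \eqref{eqn:minor-upper} gives
\begin{equation*}
\varepsilon\floor{D^2/2d}\le2D(C_2+a/a').
\end{equation*}
This is false for large $D$, so \eqref{eqn:claim} holds.
\end{proof}

\section{Eigenforms in the spectral halo}\label{sec:halo}

From now on $N$ is a positive integer prime to $p$. Let $\gamma=1+p$ if $p$ is odd and $\gamma=5$ if $p=2$. A $p$-adic weight is a continuous character $\kappa:\Z_p^\times\to\C_p^\times$. The weights with a given restriction to the torsion subgroup form a component of weight space, and $w_\kappa=\kappa(\gamma)-1$ identifies that component with the open unit disc.

Let $M_\kappa^\dagger$ be the space of overconvergent modular forms of weight $\kappa$ and tame level $\Gamma_1(N)$. On each component there is a series $P(w,T)\in\Z_p[\![w,T]\!]$ with $P(w_\kappa,T)=\det(1-TU_p\mid M_\kappa^\dagger)$ (see \cite{Coleman,ColemanMazur,Buzzard}).

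\begin{definition}\label{defn:halo}
A real number $\delta>0$ is a \emph{halo width} for $(N,p)$ if there are integers $d,e\ge1$ such that the following holds on each component of weight space. There are monic polynomials $R_\alpha(w,Y)$ in $Y$, indexed by $\alpha\in e^{-1}\Z_{\ge0}$, of degree at most $d$ and with coefficients analytic on the annulus $0<v(w)<\delta$, such that for every $\kappa$ in this annulus:
\begin{enumerate}
\item[(a)] the non-zero eigenvalues of $U_p$ on $M_\kappa^\dagger$, with multiplicity, are the roots of the polynomials $R_\alpha(w_\kappa,Y)$;
\item[(b)] every root of $R_\alpha(w_\kappa,Y)$ has valuation $\alpha\,v(w_\kappa)$.
\end{enumerate}
\end{definition}

The halo conjecture of Coleman--Mazur and Buzzard--Kilford (see \cite[Conjecture 1.2]{LWX}) says that, over a thin enough boundary annulus, the eigencurve is a disjoint union of finite flat pieces on which $v(a_p)/v(w)$ is constant. It also says that these constants tend to infinity and that, counted with multiplicity and apart from finitely many, they form a finite union of arithmetic progressions of rational numbers. In particular their denominators and multiplicities are bounded. Taking for $R_\alpha$ the characteristic polynomial of $U_p$ on the part where the constant is $\alpha$, we see that the conjecture provides a halo width.

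\begin{theorem}[Buzzard--Kilford, Roe, Diao--Yao]\label{thm:halo}
A halo width exists for every $(N,p)$. One can take $\delta=3$ for $(N,p)=(1,2)$ and $\delta=1$ for $(N,p)=(1,3)$.
\end{theorem}

\begin{proof}
The two explicit cases are the main theorems of \cite{BuzzardKilford} and \cite{Roe}. The halo conjecture in general is the main theorem of \cite{DiaoYao}, which builds on the case of definite quaternion algebras treated by Liu, Wan, and Xiao in \cite{LWX}.
\end{proof}

Let $m\geq1$, and let $\chi$ be a Dirichlet character modulo $Np^m$ whose $p$-part $\chi_p$ has conductor exactly $p^m$. For an integer $k$, let $\kappa_k(x)=x^k\chi_p(x)$ and $w_k=w_{\kappa_k}=\chi_p(\gamma)\gamma^k-1$. Classical forms of weight $k\ge2$, level $Np^m$ and character $\chi$ embed in $M^\dagger_{\kappa_k}$ compatibly with $U_p$ (\cite{Coleman,ColemanHigher}). Every $f\in\cF_\chi(X)$ has level divisible by $p^m$, so it is an eigenvector for $U_p$ with eigenvalue $a_p(f)$.

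\begin{definition}\label{defn:in-halo}
Such a character $\chi$ is \emph{in the halo} if there is a halo width $\delta$ with $v(w_k)<\delta$ for all integers $k$ satisfying $\chi(-1)=(-1)^k$.
\end{definition}

\begin{proposition}\label{prop:m0}
There is an integer $m_0=m_0(N,p)$ such that $\chi$ is in the halo whenever $m\ge m_0$. One can take $m_0(1,2)=m_0(1,3)=2$.
\end{proposition}

\begin{proof}
If $p$ is odd and $m\ge2$, then $v(w_k)=1/(p^{m-2}(p-1))$. If $p=2$ and $m\ge3$, then $v(w_k)=2^{3-m}$. If $Np^m=4$, then $k$ is odd and $v(w_k)=v(5^k-1)=2$. Now apply Theorem \ref{thm:halo}.
\end{proof}

Theorem \ref{thm:halo} enters our main results only through Proposition \ref{prop:m0}. In particular, the cases $(N,p)=(1,2)$ and $(1,3)$ do not depend on \cite{DiaoYao}.

\section{Logarithms of $U_p$-eigenvalues}\label{sec:log-eigenvalues}

Assume that $\chi$ is in the halo, and let $\delta$, $d$, and $e$ be as above. Choose a positive multiple $M$ of $2(p-1)$ with $v(\gamma^M-1)>\delta$. Fix an integer $k_0$ with $\chi(-1)=(-1)^{k_0}$, and abbreviate $\omega=w_{k_0}$. The weights $\kappa_k$ with $k\equiv k_0\bmod M$ all lie in one component. From now on the $R_\alpha$ are those of this component.

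We use the coordinate $z$ given by $w=\omega(1+z)$, and we write $z_k$ for its value at $w_k$. Put
\begin{equation*}
\sigma=\frac{|\gamma^M-1|}{|\omega|}<1,\qquad \xi(z)=k_0+\frac{1}{\log\gamma}\log\left(1+\frac{\omega z}{1+\omega}\right).
\end{equation*}
The series $\xi$ is non-constant, and it converges on $|z|\le1$ because $|\omega|<1$. Since $1+w_k=(1+\omega)\gamma^{k-k_0}$, for all $k\equiv k'\equiv k_0\bmod M$ we have
\begin{equation}\label{eqn:zk}
\xi(z_k)=k,\qquad|z_k|\le\sigma,\qquad|z_k-z_{k'}|=\sigma\,|(k-k')/M|.
\end{equation}
In particular $v(w_k)=v(\omega)$.

\begin{lemma}\label{lemma:local-field}
There is a finite extension $E_0$ of $\Q_p$ that contains the non-zero eigenvalues of $U_p$ on $M_{\kappa_k}^\dagger$ for all $k$ with $\chi(-1)=(-1)^k$.
\end{lemma}

\begin{proof}
The series $P(w_k,T)$ has coefficients in $\Q_p(\chi_p(\gamma))$. So the conjugates of an eigenvalue over this field are eigenvalues with the same valuation, and there are at most $d$ of those. A $p$-adic field has only finitely many extensions of degree at most $d$.
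\end{proof}

We can now prove \eqref{eqn:analytic-intro}. The first step is to turn constancy of a valuation into estimates for the coefficients of a series, by the maximum modulus principle. On a disc, this technique is used in \cite[Proposition 1.2]{Bergdall}.

\begin{proposition}\label{prop:halo-log}
There is a constant $C_0\geq1$, independent of $\alpha$, such that whenever $R_\alpha$ has positive degree the set
\begin{equation*}
\cC_\alpha=\{(z,\log a) : |z|<1\text{ and }R_\alpha(\omega(1+z),a)=0\}
\end{equation*}
is a logarithmic curve of residue $\alpha$ for the data $(d,C_0,\sigma,\xi)$.
\end{proposition}

\begin{proof}
Let $\widetilde R(w,Y)$ be the monic polynomial whose roots are the numbers $u=a^ew^{-e\alpha}$, as $a$ runs over the roots of $R_\alpha(w,Y)$. Since $e\alpha$ is an integer, its coefficients are analytic on $0<v(w)<\delta$. They are bounded by $1$, because $|u|=1$ everywhere.

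Choose a rational $\eta>0$ with $\eta<v(\omega)<\delta-\eta$, and put $\theta=p^{-\eta}$. If $F=\sum_{i\in\Z}F_iw^i$ is bounded by $1$ on the two circles $v(w)=v(\omega)\pm\eta$, then $|F_i\omega^i|\le\theta^{|i|_\infty}$ for all $i$. It follows that $|F(w)-F(\omega)|\le\theta$ on the circle $\Sigma=\{|w|=|\omega|\}$. Apply this to the coefficients of $\widetilde R$. If $w\in\Sigma$ and $\widetilde R(w,u)=0$, we get $|\widetilde R(\omega,u)|\le\theta$. So $|u-u_0|\le\theta^{1/d}$ for some root $u_0$ of $\widetilde R(\omega,Y)$.

By Lemma \ref{lemma:local-field}, $u_0$ is a unit in the fixed field $E_0$. Since $\theta^{1/d}<1$ is also fixed, there is an integer $n\ge1$, independent of $\alpha$, $w$ and $u$, such that $|u^n-1|\le|p|^2$. For $w=\omega(1+z)$ with $|z|<1$, we now have
\begin{equation*}
\log a=\alpha L(z)+\beta,\qquad\text{where }\beta=\alpha\log\omega+\frac{1}{en}\log(u^n).
\end{equation*}
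As $|\alpha|\le|e|^{-1}$, both $|\alpha|$ and $|\beta|$ are bounded by a constant $C_0$ that does not depend on $\alpha$.

It remains to see that the numbers $\beta$ are the roots of a monic polynomial with analytic coefficients. Let $\mathcal A$ be the ring of analytic functions on $\Sigma$. The affinoid algebra $\mathcal A[Y]/(R_\alpha)$ is free over $\mathcal A$ of rank $\deg R_\alpha$. In it, the element $U=(Y^ew^{-e\alpha})^n-1$ has supremum seminorm at most $|p|^2$, so the series $\log(1+U)$ converges. Take for $H$ the characteristic polynomial of $\alpha\log\omega+(en)^{-1}\log(1+U)$ over $\mathcal A$, restricted to $|z|<1$.
\end{proof}

\section{Logarithms of Weil numbers}\label{sec:weil}

Let $f\in\cF_\chi(X)$ have weight $k$. The level of $f$ and the conductor of $\chi$ are divisible by the same positive power of $p$, so $|a_p(f)|_\infty=p^{(k-1)/2}$ by \cite[Theorem 4.6.17]{Miyake}. The same holds for all Galois conjugates of $f$. Thus $a_p(f)$ is a \emph{Weil number of weight $k-1$}, meaning an algebraic integer all of whose conjugates have absolute value $p^{(k-1)/2}$. It divides $p^{k-1}$, and so
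\begin{equation}\label{eqn:slope-range}
0\le v(a_p(f))\le k-1.
\end{equation}

We will use the following form of Yu's theorem on $p$-adic linear forms in logarithms (\cite{Yu}).

\begin{theorem}[Yu]\label{thm:yu}
Let $\eta_1,\dots,\eta_r$ be non-zero algebraic numbers. There is a $C>0$ such that, if $X\ge2$ and $h_1,\dots,h_r$ are integers in $[-X,X]$ with $\prod_j\eta_j^{h_j}\ne1$, then $|\prod_j\eta_j^{h_j}-1|\ge X^{-C}$.
\end{theorem}

\begin{lemma}\label{lemma:weil}
Let $K$ be a number field. There are a Diophantine vector $c\in\C_p^r$ and a constant $C_K\ge1$ with the following property. If $k\geq 2$ and $a\in K$ is a Weil number of weight $k-1$, then $\log a=c\cdot h$ for some $h\in\Z^r$ with all $|h_j|_\infty\le C_Kk$.
\end{lemma}

\begin{proof}
The number $a$ belongs to the finitely generated group $\Gamma=\cO_K[1/p]^\times$, and its logarithmic height is $\frac12(k-1)\ln p$. By the $S$-unit theorem, the height extends to a norm on $\Gamma\otimes\R$. So the coordinates of $a$ in a fixed basis of $\Gamma$ modulo torsion are $O(k)$.

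The group $\log\Gamma\subset\C_p$ is finitely generated and torsion-free. Let $c_j=\log\epsilon_j$, for $1\le j\le r$ and $\epsilon_j\in\Gamma$, be a basis. The coordinates $h_j$ of $\log a$ are fixed linear functions of the coordinates of $a$, so they too are $O(k)$.

To see that $c$ is Diophantine, choose $n\ge1$ with $|\epsilon_j^n-1|\le|p|^2$ for all $j$. For non-zero $h\in\Z^r$ we have
\begin{equation*}
0\neq|n|\,|c\cdot h|=\Bigl|\prod_j\epsilon_j^{nh_j}-1\Bigr|.
\end{equation*}
Now apply Theorem \ref{thm:yu} with $\eta_j=\epsilon_j^n$.
\end{proof}

\section{Counting newforms}\label{sec:count}

We first count within one family, keeping the notation of Section \ref{sec:log-eigenvalues}. The essential point is the way the bound depends on $\alpha$.

\begin{proposition}\label{prop:one-family}
Let $K$ be a number field and $\varepsilon>0$. For $\alpha\in e^{-1}\Z_{>0}$ and $X\geq2$, let $W_\alpha(X)$ be the set of $k\equiv k_0\bmod M$ for which some $f\in\cF_\chi(X)$ of weight $k$ has $a_p(f)\in K$ and $v(a_p(f))=\alpha\,v(\omega)$. Then
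\begin{equation*}
\#W_\alpha(X)\ll|\alpha|^{-1}X^\varepsilon,
\end{equation*}
with an implied constant independent of $\alpha$ and $X$.
\end{proposition}

\begin{proof}
We may assume that $W_\alpha(X)$ is non-empty. Take $c$ and $C_K$ from Lemma \ref{lemma:weil}, and put $X'=C_KX$. For each $k\in W_\alpha(X)$ choose a form $f$ as in the statement, and write $\log a_p(f)=c\cdot h(k)$. The coordinates of $(k,h(k))$ lie in $[-X',X']$. By Definition \ref{defn:halo}, $a_p(f)$ is a root of $R_\alpha(w_k,Y)$. So $(z_k,c\cdot h(k))$ lies on the logarithmic curve $\cC_\alpha$ of Proposition \ref{prop:halo-log}.

Let $s$ be the least integer with $p^s\ge(X')^\varepsilon$. Fix $k_1\equiv k_0\bmod M$, and put
\begin{equation*}
S=\{(k,h(k)) : k\in W_\alpha(X)\text{ and }k\equiv k_1\bmod Mp^s\}.
\end{equation*}
For these $k$, \eqref{eqn:zk} gives $\xi(z_k)=k$ and $|z_k-z_{k_1}|/\sigma\le(X')^{-\varepsilon}$. So Lemma \ref{lemma:auxiliary}, applied at the point $z_{k_1}$, shows that $S$ satisfies \eqref{eqn:flat} with $X'$ in place of $X$. The constant $A$ does not depend on $\alpha$, $k_1$, or $X$.

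By Proposition \ref{prop:determinant}, there is a non-zero $G$ of degree at most $B$ such that $G(\xi(z_k),c\cdot h(k))=0$ for all points of $S$. Here $B$ is also independent of $\alpha$, $k_1$, and $X$. The $z_k$ are distinct, so Proposition \ref{prop:zeros} gives $\#S\ll|\alpha|^{-1}$. There are $p^s\ll X^\varepsilon$ choices for $k_1$ modulo $Mp^s$, and the result follows.
\end{proof}

Here is the main result. By Proposition \ref{prop:m0}, it contains \eqref{eqn:main-intro}.

\begin{theorem}\label{thm:main}
Assume that $\chi$ is in the halo. For every number field $K$ and every $\varepsilon>0$,
\begin{equation*}
\#\{f\in\cF_\chi(X) : a_p(f)\in K\}\ll_{N,\chi,K,\varepsilon}X^{1+\varepsilon}.
\end{equation*}
\end{theorem}

\begin{proof}
It is enough to count the forms whose weight lies in one class $k_0\bmod M$. By Definition \ref{defn:halo} and \eqref{eqn:slope-range}, such a form has $v(a_p(f))=(i/e)v(\omega)$ for an integer $i$ with $0\le i\le I$, where $I=eX/v(\omega)$. Distinct newforms of weight $k$ are linearly independent eigenvectors of $U_p$. So at most $d$ of them share a given pair $(k,i)$.

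The forms with $i=0$ therefore contribute at most $dX$. By Proposition \ref{prop:one-family}, the others contribute
\begin{equation*}
\ll X^\varepsilon\sum_{1\le i\le I}p^{v(i)}\le X^\varepsilon\sum_{p^j\le I}p^j\cdot\frac{I}{p^j}\ll X^{1+\varepsilon}\ln X.
\end{equation*}
Since $\varepsilon$ is arbitrary, the theorem is proven.
\end{proof}

\begin{corollary}\label{cor:discriminant}
Assume that $\chi$ is in the halo. Fix $\Delta\geq1$ and $0<\varepsilon<1$.
\begin{enumerate}
\item[(a)] The proportion of $f\in\cF_\chi(X)$ with $|\operatorname{disc}\Q(f)|_\infty\le\Delta$ is $O(X^{-1+\varepsilon})$.
\item[(b)] For all but $O(X^{1-\varepsilon/2})$ weights $k\le X$, there are at most $k^\varepsilon$ such forms of weight $k$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Hermite's theorem, the fields of discriminant bounded by $\Delta$ all lie in one number field $K$. For $k$ of the right parity, the dimension of the space of cusp forms of weight $k$, level $Np^m$ and character $\chi$ is asymptotic to a positive multiple of $k$ (\cite{CohenOesterle}). Each newform accounts for at most $N$ of these dimensions, so $\#\cF_\chi(X)\gg X^2$ for large $X$. Now (a) follows from Theorem \ref{thm:main}.

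For (b), apply the theorem with $\varepsilon/2$. It shows that the number of exceptional weights in an interval $[Y,2Y]$ is $O(Y^{1-\varepsilon/2})$. Sum over dyadic intervals.
\end{proof}

The field $K$ may be replaced by certain infinite extensions, such as the field $\Q(\mu_{p^\infty})$ over which Hecke fields are measured in \cite{Hida}.

\begin{corollary}\label{cor:infinite}
Theorem \ref{thm:main} holds for every subfield $K\subset\overline\Q$ that has only finitely many places above $p$.
\end{corollary}

\begin{proof}
Choose a number field $K_0\subset K$ with as many places above $p$ as $K$ has. For every finite extension of $K_0$ inside $K$, the degree equals the local degree at our chosen place. So the intersection of $K$ with the $p$-adic field $E_0K_0$ is a number field. By Lemma \ref{lemma:local-field}, it contains every $a_p(f)$ that lies in $K$.
\end{proof}

The hypothesis on the nebentype can also be replaced by one on the local type.

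\begin{corollary}\label{cor:twist}
Fix $n\geq1$, a number field $K$, and $\varepsilon>0$. Consider the cuspidal newforms $g$ of level dividing $Np^n$, with any character, whose local component at $p$ is a principal series $\pi(\mu_1,\mu_2)$ with $\mu_1/\mu_2$ of conductor at least $p^{m_0(N,p)}$. The number of such $g$ with weight in $[2,X]$ and $\Q(g)\subset K$ is $O(X^{1+\varepsilon})$.
\end{corollary}

\begin{proof}
Let $p^m$ be the conductor of $\mu_1/\mu_2$. Choose a Dirichlet character $\psi$ modulo $p^n$ such that twisting by $\psi$ makes $\mu_1$ unramified. The newform $f$ attached to $g\otimes\psi$ has level dividing $Np^m$, and the $p$-part of its character $\chi$ has conductor $p^m$. So $\chi$ is in the halo. Moreover $\Q(f)$ lies in the field generated over $K$ by the values of $\psi$. There are finitely many possibilities for $(\psi,\chi)$, and $(f,\psi)$ determines $g$. Now apply Theorem \ref{thm:main}.
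\end{proof}

\section{An example (after Buzzard and Kilford)}\label{sec:example}

In this section $N=1$, $p=2$, and $\chi$ is the non-trivial character modulo $4$. For odd $k\ge3$ the space $S_k(\Gamma_1(4))$ has dimension $(k-3)/2$ and is entirely new, so $\#\cF_\chi(X)\sim X^2/8$. By \cite{BuzzardKilford} we may take $d=e=1$. The newforms of weight $k$ have the distinct slopes $v(a_2)=2,4,\dots,k-3$, and the slope $2i$ corresponds to $\alpha=i$. In particular $a_2(f)\in\Q_2$ for every $f$.

The slopes alone do not limit the Hecke fields here. For instance, let $\pi=(1\pm\sqrt{-7})/2$, with the sign chosen so that $v(\pi)=1$. Then $\pi^{2i}\bar\pi^{k-1-2i}$ is a Weil number of weight $k-1$ and slope $2i$ that lies in $\Q_2$. So the single field $\Q(\sqrt{-7})$ contains a candidate for every $a_2(f)$.

Theorem \ref{thm:main} shows that these candidates almost never occur. For imaginary quadratic fields we can say a little more.

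\begin{proposition}\label{prop:level4}
Let $K$ be an imaginary quadratic field. For $X\ge5$,
\begin{equation*}
X\ll\#\{f\in\cF_\chi(X) : a_2(f)\in K\}\ll X\ln X,
\end{equation*}
and the implied constants do not depend on $K$.
\end{proposition}

\begin{proof}
If $k\equiv1\bmod4$ and $k\ge5$, then $\frac14\sum_{x\in\Z[\sqrt{-1}]}x^{k-1}q^{x\bar x}$ is a newform of level $4$ with rational coefficients. This gives the lower bound.

If $a_2(f)$ is rational, then its valuation is $(k-1)/2$. That happens at most once in each weight. Otherwise $K=\Q(a_2(f))$ lies in $\Q_2$, so $2$ splits as $\mathfrak p\bar{\mathfrak p}$, where $\mathfrak p$ is the prime singled out by $v$. If $f$ has slope $2i$, then $a_2(f)$ generates $\mathfrak p^{2i}\bar{\mathfrak p}^{k-1-2i}$. Write $\mathfrak p^h=(\varpi)$, where $h$ is the class number of $K$. The units of $K$ are roots of unity, so
\begin{equation*}
h\log a_2(f)=2i\log\varpi+(k-1-2i)\log\bar\varpi.
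\end{equation*}
For fixed $i$, this places the pairs $(k,\log a_2(f))$ on a line. Propositions \ref{prop:halo-log} and \ref{prop:zeros}, with $B=1$, show that only $O(|i|^{-1})$ weights occur, uniformly in $K$. Now sum over $i\le X$.
\end{proof}

The lower bound shows that the exponent $1$ in Theorem \ref{thm:main} is best possible.

\section{Comparison with Maeda-type expectations}\label{sec:maeda}

Conjectures of Maeda's type predict that the \emph{degree} of $\Q(f)$ is usually large. Theorem \ref{thm:main} does not prove this. It leaves open the possibility that many newforms have Hecke fields of bounded degree, as long as those fields are mostly different from one another. For example, Proposition \ref{prop:level4} implies that if a positive proportion of the newforms of level $\Gamma_1(4)$ and odd weight at most $X$ had imaginary quadratic Hecke fields, then $\gg X/\ln X$ different fields would occur. We cannot exclude that.

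Nor does the method reach level one. The proof compares a form of weight near $X$ with forms of many other weights near $X$ in the same family, and in the halo every family passes over all the weights $k\equiv k_0\bmod M$. This fails at the center of weight space. For $p>3$, \cite[Theorem 7.4]{Bergdall} shows that a disc around an integer weight, over which there is a family of constant slope $h\geq1$, contains only $O(1+X/h)$ of the integer weights in $[2,X]$. That number is bounded when $h$ is comparable to $X$.

Finally, our bound depends on $K$ itself, through Theorem \ref{thm:yu}. Proposition \ref{prop:level4} suggests that it should depend only on the degree.

\begin{question}
Assume that $\chi$ is in the halo. Can the implied constant in Theorem \ref{thm:main} be chosen to depend on $K$ only through $[K:\Q]$?
\end{question}

\end{document}
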